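\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\oo}{\mathfrak{o}}
\DeclareMathOperator{\Aug}{Aug}
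\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Contact Homology And Linearization With DGA Homotopies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Pardon's cobordism maps between contact dg-algebras are independent of choices, and compatible with composition, up to homotopy of dg-algebras. Thus the contact dg-algebra is a functor to the homotopy category of commutative dg-algebras, and the linearized contact homology of an exact filling is an invariant of the filling.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The contact dg-algebra of a closed contact manifold is freely generated by its good Reeb orbits. An exact cobordism induces a map of these algebras, and in particular an exact filling induces an augmentation. Linearizing at this augmentation gives the linearized contact homology of the filling. For the result to be an invariant, one has to control how the augmentation depends on the auxiliary choices.

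Eliashberg--Givental--Hofer \cite{EGH} predicted that different choices give maps that are homotopic as maps of dg-algebras. The constructions of contact homology by Pardon \cite{P19} and Bao--Honda \cite{BH} provide a weaker relation.

\begin{introthm}[Pardon \cite{P19}]\label{thm:pardon}
An exact cobordism induces a map of contact dg-algebras. Up to chain homotopy, this map depends only on the deformation class of the cobordism and respects composition. Trivial cobordisms induce quasi-isomorphisms.
\end{introthm}

Chaidez combined this with a Whitehead theorem to obtain an invariance result for linearization. He calls two augmentations weakly equivalent if one is the pullback of the other by a quasi-isomorphism of the algebra.

\begin{introthm}[Chaidez \cite{Ch}]\label{thm:chaidez}
The set $\Aug(Y,\xi)$ of weak equivalence classes of augmentations is a contact invariant, as is the isomorphism type of the linearized homology of each class.
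\end{introthm}

As explained in \cite[\S 3.2]{Ch}, this does not attach a class or a linearized homology group to a filling, and it gives no functoriality. Algebra alone cannot supply these from Theorem \ref{thm:pardon}, since chain homotopic augmentations can have linearized homologies of different ranks (Example \ref{ex:chain}). In this paper we construct the missing dg-algebra homotopies.

Let $\mathbf{Cob}_n$ be the category of closed co-oriented contact $(2n-1)$-manifolds and deformation classes of exact cobordisms, directed from the positive end to the negative end. Let $\mathbf{Ho}$ be the category of $\Z/2$-graded Sullivan algebras over $\Q$ and dg-algebra homotopy classes of maps.

\begin{introthm}[Main Theorem]\label{thm:main}
Pardon's contact dg-algebra defines a symmetric monoidal functor
\[
A:\mathbf{Cob}_n\to\mathbf{Ho}\qquad\text{whose homology is contact homology.}
\]
In particular, the following hold for arbitrary choices of Floer data.
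\begin{itemize}
\item[(a)] The algebra $A(Y,\xi)$ is well defined up to canonical isomorphism in $\mathbf{Ho}$.
\item[(b)] The dg-algebra homotopy class of the map $\Phi_X$ of an exact cobordism $X$ depends only on the deformation class of $X$.
\item[(c)] The maps $\Phi_{X'\#X''}$ and $\Phi_{X''}\circ\Phi_{X'}$ are homotopic as maps of dg-algebras.
\end{itemize}
\end{introthm}

There are no hypotheses on dimension, Chern class or Reeb dynamics. To state the consequences for linearization, call an isomorphism of linearized homologies \emph{inner} if it is induced by homotopies of augmentations (Definition \ref{def:inner}).

\begin{introthm}[Linearization]\label{thm:lin}
The set $\Aug_h(Y,\xi)$ of homotopy classes of augmentations is a contact invariant that surjects onto $\Aug(Y,\xi)$. Each class $[\epsilon]$ has a linearized contact homology $LCH_{[\epsilon]}(Y,\xi)$, defined up to an isomorphism that is canonical modulo inner automorphisms. Moreover:
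\begin{itemize}
\item[(a)] An exact cobordism $X:Y^+\to Y^-$ induces maps
\[
X^*:\Aug_h(Y^-)\to\Aug_h(Y^+)\qquad\text{and}\qquad LCH_{X^*[\epsilon]}(Y^+)\to LCH_{[\epsilon]}(Y^-),
\]
the second defined modulo inner automorphisms. They are deformation invariant and functorial.
\item[(b)] An exact filling $W$ determines a class $[\epsilon_W]$, and so a group $LCH(W)$, depending only on its deformation class. One has $X^*[\epsilon_W]=[\epsilon_{X\#W}]$.
\item[(c)] If $(W,\lambda)$ is a Liouville domain with non-degenerate boundary, then the action-filtered groups $LCH^L(W,\lambda)$ form a persistence module whose isomorphism class depends only on $(W,\lambda)$.
\end{itemize}
\end{introthm}

The absence of these homotopies remains an obstacle in recent work, e.g.\ Zhou \cite{Z}. Avdek, Bao, Dimitroglou Rizell and Zhou have announced a proof of homotopy invariance, building on the geometric cylinder objects of Avdek (see \cite[\S 1.2]{A} and \cite{ALZ}). To our knowledge it has not yet appeared, and we do not use that approach. Ishikawa \cite{I} has given a separate construction of symplectic field theory by Kuranishi structures, with its own invariance arguments. Our results concern the maps of \cite{P19} themselves and need no new analysis.

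Here is the idea. Given a family of cobordisms over $[0,1]$, a dg-algebra homotopy amounts to a system of curve counts with values in differential forms on $[0,1]$, as in Fukaya's pseudo-isotopies \cite{F}. The counts must be multiplicative for fiber products of moduli spaces over $[0,1]$, and ordinary singular chains have no such product. We therefore use chains on spaces of \emph{local sections} over $[0,1]$. These have a strictly commutative fiber product, and Pardon's gluing theorem shows that their germs compute the homology of the fibers, even at the broken cobordism. Fundamental chains of the fibers then extend locally, and we patch the extensions with polynomial forms.

Section \ref{sec:algebra} contains the homological algebra. Section \ref{sec:virtual} states what we use from \cite{P16,P19}. The homotopy is constructed in Section \ref{sec:families}, and Theorems \ref{thm:main} and \ref{thm:lin} are deduced in Section \ref{sec:contact}.

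\section{Homological Algebra}\label{sec:algebra}

All complexes are over $\Q$ and graded by $\Z$ or $\Z/2$, with differential of degree $-1$ and Koszul signs. A \emph{cdga} is a unital graded-commutative dg-algebra. We write
\[
\Lambda=\Q[s,ds]\qquad\text{with}\qquad |s|=0\quad\text{and}\quad|ds|=-1.
\]
An element $\gamma\in\Lambda\otimes N$ is a \emph{path} in $N$, with endpoints $\gamma(0)$ and $\gamma(1)$. The endpoints of a path that is a cycle are homologous.

\subsection{Homotopies} This material is standard (cf.\ \cite{FHT} and \cite[\S 2]{Ch}). We give proofs that work in either grading.

\begin{definition}
A cdga is \emph{Sullivan} if it is free on generators $v_1,v_2,\dots$ such that each $\partial v_i$ is a polynomial in $v_1,\dots,v_{i-1}$.
\end{definition}

Maps from a Sullivan algebra lift through surjective quasi-isomorphisms. Indeed, one lifts the generators in order and corrects each lift by an element of the acyclic kernel.

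\begin{definition}
An \emph{interval} is a cdga $\Omega$ with homology $\Q$ and a surjective cdga map $(e_0,e_1):\Omega\to\Q\times\Q$. An \emph{$\Omega$-homotopy} between cdga maps $\Phi_0,\Phi_1:A\to A'$ is a cdga map
\[
H:A\to\Omega\otimes A'\qquad\text{with}\qquad (e_i\otimes1)\circ H=\Phi_i.
\]
A \emph{homotopy}, written $\Phi_0\simeq\Phi_1$, is a $\Lambda$-homotopy.
\end{definition}

\begin{lemma}[Path Space]\label{lem:path}
Let $f:M\to N$ be a quasi-isomorphism and let $g:N\to R$ be a chain map with the same image as $gf$. Set
\[
\Pi(f,g)=\{(m,\gamma)\in M\times(\Lambda\otimes N)\;:\;\gamma(1)=f(m)\text{ and the path }g\gamma\text{ is constant}\}.
\]
Then $(m,\gamma)\mapsto\gamma(0)$ is a surjective quasi-isomorphism $\Pi(f,g)\to N$.
\end{lemma}

\begin{proof}
Given $n\in N$, choose $m$ with $gf(m)=g(n)$ and take $\gamma=(1-s)n+sf(m)$. This proves surjectivity. By the five lemma, $f$ restricts to a quasi-isomorphism $f':\ker(gf)\to\ker g$. The paths in $\ker g$ that start at $0$ form an acyclic complex, which surjects onto $\ker g$ by $\gamma\mapsto\gamma(1)$. The kernel of our map is the pullback of this surjection along $f'$, so it is acyclic.
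\end{proof}

\begin{lemma}[Homotopy]\label{lem:homotopy}
Consider maps $A\to A'$ with $A$ Sullivan.
\begin{itemize}
\item[(a)] If $\Omega$ is an interval that receives a cdga map $f:\Lambda\to\Omega$ commuting with $e_0$ and $e_1$, then $\Omega$-homotopic maps are homotopic.
\item[(b)] Homotopy is an equivalence relation, and it is compatible with composition.
\item[(c)] If $A'$ is also Sullivan, then every quasi-isomorphism $A\to A'$ is a homotopy equivalence.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), lift the $\Omega$-homotopy to $\Pi(f,(e_0,e_1))\otimes A'$ and project to $\Lambda\otimes A'$. The endpoints are unchanged because $e_i\gamma$ is constant. In (b), symmetry comes from $s\mapsto1-s$, and transitivity is (a) for two copies of $\Lambda$ glued end to end. The rest of (b) is clear. For (c), lift the identity of $A'$ to $\Pi(\Phi,0)$, where $\Phi$ is the given map. This gives $\Psi$ with $\Phi\Psi\simeq\mathrm{Id}$. Since $\Psi$ is a quasi-isomorphism, it has a right homotopy inverse too, so both maps are invertible up to homotopy.
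\end{proof}

\subsection{Linearization} Let $A$ be Sullivan, with generators spanning $V$. For a cdga map $h:A\to R$, let $LC(A,h)\cong R\otimes V$ be the dg-module of K\"ahler differentials of $A$, base changed along $h$. For an augmentation $\epsilon:A\to\Q$ this is the linearized complex $\ker\epsilon/(\ker\epsilon)^2$, with homology $LH(A,\epsilon)$. A map $\Phi:A\to A'$ induces $L\Phi:LH(A,\mu\Phi)\to LH(A',\mu)$ for each augmentation $\mu$ of $A'$.

Let $h:A\to\Lambda$ be a homotopy from $\epsilon_0$ to $\epsilon_1$. The ordering of the generators filters $LC(A,h)$ with graded pieces $\Lambda\otimes v_i$. Hence both evaluations $LC(A,h)\to LC(A,\epsilon_j)$ are quasi-isomorphisms, and we obtain an isomorphism
\[
\tau_h:LH(A,\epsilon_0)\to LH(A,\epsilon_1).
\]

\begin{definition}\label{def:inner}
An \emph{inner isomorphism} is a composite of maps of the form $\tau_h$.
\end{definition}

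\begin{lemma}[Transport]\label{lem:transport}
Let $A$ and $A'$ be Sullivan.
\begin{itemize}
\item[(a)] For $\Phi:A\to A'$ and a homotopy $h$ of augmentations of $A'$, we have $\tau_h\circ L\Phi=L\Phi\circ\tau_{h\Phi}$.
\item[(b)] For $H:\Phi_0\simeq\Phi_1$ and an augmentation $\mu$ of $A'$, we have $L\Phi_0=L\Phi_1\circ\tau_{(1\otimes\mu)H}$. In particular, homotopy equivalences induce isomorphisms on linearized homology.
\item[(c)] If $\epsilon_0\simeq\epsilon_1$, then $\epsilon_0=\epsilon_1\Psi$ for some $\Psi:A\to A$ homotopic to the identity.
\end{itemize}
\end{lemma}

\begin{proof}
In (a), $\Phi$ induces a map $LC(A,h\Phi)\to LC(A',h)$ that commutes with the evaluations. In (b), $H$ induces a $\Lambda$-linear chain map $LC(A,(1\otimes\mu)H)\to\Lambda\otimes LC(A',\mu)$ that evaluates to the linearizations of $\Phi_0$ and $\Phi_1$. The two evaluations of its target agree on homology. In (c), let $h$ be the homotopy. Lift $(\mathrm{Id},h)$ through the surjective quasi-isomorphism
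\[
\Lambda\otimes A\to\{(a,\omega)\in A\times\Lambda:\epsilon_1(a)=\omega(1)\}\qquad\text{given by}\qquad\gamma\mapsto(\gamma(1),\epsilon_1\gamma),
\]
and evaluate at $s=0$.
\end{proof}

\begin{example}[Chain Homotopy Is Too Weak]\label{ex:chain}
Let $A$ be free on an odd generator $y$ and even generators $x_0,\dots,x_3$, with $\partial y=\partial x_0=0$ and $\partial x_i=yx_{i-1}$. The even cycles form the kernel of $\sum_i x_{i-1}\,\partial/\partial x_i$. This is the raising operator of an $\mathfrak{sl}_2$-action in which $x_i$ has weight $3-2i$. So the even cycles involve only monomials of non-negative weight, and in particular no positive power of $x_2$.

Let $\epsilon_0$ kill all generators, and let $\epsilon_1$ send $x_2$ to $1$ and kill the others. These augmentations agree on homology, so they are chain homotopic. Their linearized homologies have dimensions $5$ and $3$. See \cite[\S 2]{A} for a related discussion.
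\end{example}

\subsection{Patching} We next explain how to patch cycles over an interval without losing commutativity. The construction is a version of the Thom--Whitney complex \cite{NA}.

A \emph{presheaf} $F$ assigns a $\Z$-graded complex $F(K)$ to each closed interval or point $K\subset[0,1]$, with restriction maps. We write $F_t=F(\{t\})$. A \emph{collar} of $t$ is an interval $[t,t+\delta]$ or $[t-\delta,t]$ in $[0,1]$ with $\delta>0$.

\begin{definition}
The presheaf $F$ is \emph{continuous} if $\colim_KF(K)\to F_t$ is a quasi-isomorphism whenever $K$ runs over the collars on one side of a point $t$. A family of classes $c_t\in H_0(F_t)$ is \emph{continuous} if each $t$ has, on each side, a collar $K$ and a cycle $v\in F(K)$ with $[v|_{t'}]=c_{t'}$ for all $t'\in K$.
\end{definition}

For a partition $0=t_0<\dots<t_m=1$, consider the complex of tuples
\[
a_j\in F([t_{j-1},t_j])\quad(1\le j\le m)\qquad\text{and}\qquad\gamma_j\in\Lambda\otimes F_{t_j}\quad(0\le j\le m)
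\]
such that $a_j|_{t_{j-1}}=\gamma_{j-1}(1)$ and $a_j|_{t_j}=\gamma_j(0)$. To refine a partition, restrict the $a_j$ and insert constant paths. Let $\cP F$ be the colimit over all partitions. It has evaluation maps $e_t:\cP F\to F_t$ given by
\[
e_0=\gamma_0(0),\qquad e_1=\gamma_m(1),\qquad e_t=a_j|_t\quad\text{for }t\in(t_{j-1},t_j]\text{ with }t<1.
\]
Componentwise multiplication gives associative and symmetric maps $\cP F\otimes\cP G\to\cP(F\otimes G)$ that commute with every $e_t$. For the constant presheaf $\Q$, the cdga $\cP\Q$ is a filtered colimit of chains of copies of $\Lambda$ glued end to end. So it is an interval. It satisfies the hypothesis of Lemma \ref{lem:homotopy}(a): send $\omega\in\Lambda$ to the tuple with $\gamma_0=\omega$ and all other entries $\omega(1)$.

\begin{lemma}[Patching]\label{lem:patch}
Let $\pi:F\to G$ be a surjection of presheaves, where $G$ is continuous and $H_1(G_t)=0$ for all $t$. Let $c_t\in H_0(F_t)$ be a continuous family, and let $z\in\cP G$ be a $0$-cycle with $[e_tz]=\pi c_t$ for all $t$. For $i=0,1$, let $w_i$ be a cycle representing $c_i$ with $\pi w_i=e_iz$. Then $z$ lifts to a cycle $\tilde z\in\cP F$ with $e_i\tilde z=w_i$ and $[e_t\tilde z]=c_t$ for all $t$.
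\end{lemma}

\begin{proof}
Write $z=(a_j,\gamma_j)$. Take a point $t\in[t_{j-1},t_j]$ and a cycle $v$ representing $c$ on a collar of $t$ inside this interval. Then $a_j$ and $\pi v$ are homologous at $t$. By continuity of $G$, we have $a_j=\pi v+\partial\pi b$ for some $b$ on a smaller collar. So $v+\partial b$ lifts $a_j$ there and still represents $c$. By compactness, we may refine the partition so that every $a_j$ has a closed lift $\tilde a_j$ representing $c$.

At each $t_j$ we now have two homologous cycles in $F_{t_j}$. They are the restrictions of the adjacent lifts, with $w_0$ and $w_1$ used at the two ends. Join them by a path $\gamma'$ that is a cycle. Then $\gamma_j-\pi\gamma'$ is a $0$-cycle in $\Lambda_0\otimes G_{t_j}$, where $\Lambda_0\subset\Lambda$ is the kernel of both evaluations. The homology of $\Lambda_0$ is $\Q$ in degree $-1$, so
\[
H_0(\Lambda_0\otimes G_{t_j})=H_1(G_{t_j})=0.
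\]
Thus $\gamma_j-\pi\gamma'=\partial\pi k$ with $k\in\Lambda_0\otimes F_{t_j}$, and we take $\tilde\gamma_j=\gamma'+\partial k$.
\end{proof}

\section{Virtual Chains}\label{sec:virtual}

We now review the construction of the virtual counts. The four statements labelled Fact are due to Pardon. We use his Setup I (a symplectization), Setup II (a cobordism) and Setup IV (a family of cobordisms that ends in a broken one). All cobordisms are exact.

\subsection{Trees And Modules} In each setup, buildings are indexed by a category of rooted trees, or forests in Setup IV \cite[\S 2]{P19}. Edges are labelled by Reeb orbits, and vertices by a target and a homotopy class. A morphism $T'\to T$ is a contraction, and we call $T'$ a \emph{face} of $T$. Each $T$ has a finite automorphism group, a virtual dimension $d(T)$ and an orientation line $\oo_T$. It has a compact moduli space $\Mbar(T)$, stratified by the faces, with open stratum $\cM(T)$. Trees $T_j$ with matching ends have a concatenation $\#_jT_j$, whose faces correspond to tuples of faces of the $T_j$.

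In Setups I and II, let $\cS$ consist of the trees with non-empty moduli space. This category has the following property.
\begin{itemize}
\item[$(*)$] It is closed under contraction, concatenation and passage to the pieces of a concatenation. It has finitely many isomorphism classes with a given input orbit.
\end{itemize}

A \emph{module} is a functor $F$ from $\cS$ to $\Z$-graded complexes, with natural, associative and symmetric maps $\bigotimes_jF(T_j)\to F(\#_jT_j)$. In Setup II, a module includes modules for the two ends. The constant module is denoted $\Q$. The module $\Q[\cS]$ of cellular chains is spanned at $T$ by the lines $\oo_{T'}$ of its faces, in degree $d(T')$. Its structure maps are those obeyed by fundamental chains. In particular, $\partial T$ is the sum of the codimension one faces $T'$ with weights $1/|\Aut(T'/T)|$.

Let $\cH(T;F)$ be the complex of natural transformations $\Q[\cS]\to F$ over the faces of $T$. A $0$-cycle $v$ is a natural collection of chains
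\begin{equation}\label{eq:master}
v(T'):\oo_{T'}\to F(T')_{d(T')}\qquad\text{with}\qquad\partial v(T')=v(\partial T').
\end{equation}
Using only the proper faces gives a quotient complex $\cH(\partial T;F)$. A tree is \emph{maximal} if it is not a proper face of another tree.

\begin{fact}[Induction {\cite[\S 4]{P19}}]\label{fact:induction}
Module maps $\Q[\cS]\to F$ can be built by a well-founded induction over isomorphism classes of maximal trees, starting from any given maps on the ends. At a maximal $T$, the earlier choices determine by concatenation an $\Aut(T)$-invariant $0$-cycle in $\cH(\partial T;F)$. One may continue with any invariant $0$-cycle in $\cH(T;F)$ that lifts it.
\end{fact}

This is combinatorial and uses only $(*)$: maximal trees generate $\Q[\cS]$ freely under concatenation, and finiteness makes the order well-founded. It follows that maps from $\Q[\cS]$ lift through surjective quasi-isomorphisms of modules, extending any given lifts on the ends.

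\subsection{Atlases} Thickening data are attached to \emph{connected} trees \cite[\S 3]{P19}. One selects a finite invariant set of them for each connected maximal tree, enough to cover its moduli space. Taking the union over the connected subtrees of $T$ gives a finite implicit atlas $B(T)$ on $\Mbar(T)$, with
\[
B(T)\subset B(T')\quad\text{for }T'\to T\qquad\text{and}\qquad\textstyle\bigsqcup_jB(T_j)\subset B(\#_jT_j).
\]
Each $I\subset B(T)$ has a thickened moduli space $\Mbar(T)_I$, an action of a finite group $\Gamma_I$, and a map $\kappa_I$ from $\Mbar(T)_I$ to a vector space $E_I=\bigoplus_{\beta\in I}E_\beta$. For $I\subset J$ there is a forgetful map $\psi_{IJ}$ from $\{\kappa_{J\setminus I}=0\}\subset\Mbar(T)_J$ to $\Mbar(T)_I$. Let $Z_I(T)\subset\Mbar(T)_I$ be the regular locus. In a family, regular means that the linearized operator is surjective \emph{without} varying the parameter \cite[\S 1.4]{P19}.

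\begin{fact}[Gluing {\cite[Thms 3.31 and 3.32]{P19}}]\label{fact:gluing}
Let $y\in\Mbar(T)_J$ have type $T'$, and suppose that $\kappa_{J\setminus I}(y)=0$ and $\psi_{IJ}(y)\in Z_I(T)$. Then a neighborhood of $y$ is regular and is homeomorphic to a neighborhood of the base point in
\[
G_{T'/\!/T}\times E_{J\setminus I}\times\R^k.
\]
Here $G_{T'/\!/T}$ is the space of gluing parameters. It is a topological manifold with boundary, whose boundary is the union of the proper faces. The homeomorphism respects the stratification, the map $\kappa_{J\setminus I}$ and the parameter of the family. The manifolds $Z_I(T)$ are oriented by $\oo_T\otimes\oo_{E_I}$, compatibly with faces and concatenation.
\end{fact}

\subsection{The Virtual Complex} For $I\subset J\subset B\subset B(T)$, let $Z_{IJB}(T)$ be the space of triples $(e,r,y)\in E_B\times\R_{\ge0}^B\times Z_J(T)$ such that
\[
I_r:=\{\beta:r_\beta>0\}\subset I,\qquad\kappa_\beta(y)=r_\beta e_\beta\ \text{ for }\beta\in J,\qquad\psi_{I_rJ}(y)\in Z_{I_r}(T).
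\]
Its subspace $\{e=0\}$ maps to $\Mbar(T)$. Following \cite[\S 4]{P16} and \cite[\S 4]{P19}, set
\begin{equation}\label{eq:virtual}
\begin{aligned}
\cC(T;B)&=\hocolim_{I\subset J\subset B}\ C_{*+\dim E_B}\big(Z_{IJB}(T),\{e\ne0\};\oo_{E_B}^\vee\big)^{\Gamma_B},\\
\cE(B)&=C_{*+\dim E_B}\big(E_B,E_B\setminus0;\oo_{E_B}^\vee\big)^{\Gamma_B}.
\end{aligned}
\end{equation}
One enlarges $B$ by taking the product with fixed fundamental cycles of the new spaces $E_\beta$. The modules $\cC$ and $\cE$ are
\begin{equation}\label{eq:modules}
\cC(T)=\hocolim_{T_0\to\dots\to T_p\to T}\cC(T_0;B(T_p))\qquad\text{and}\qquad\cE(T)=\hocolim_{T_0\to\dots\to T_p\to T}\cE(B(T_p)).
\end{equation}
These homotopy colimits are total complexes with finitely many terms, one for each non-degenerate chain, taken modulo automorphisms. Projection to $e$ gives a module map $\kappa:\cC\to\cE$, and $H_*(\cE)=\Q$ canonically. All structure maps are built from pushforward and the Eilenberg--Zilber product.

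{\bf Localization.} Fix $x\in\Mbar(T)$. Replacing $\{e=0\}$ by its part over $x$ gives a quotient $\cC(T'|x)$ of $\cC(T')$ for each face $T'$. Choose $I\subset B(T)$ such that the finite set $Q\subset Z_I(T)$ of zeros of $\kappa_I$ over $x$ is non-empty. We also write $Q$ for its preimage in $Z_I(T')$, and set
\[
\cL(T')=C_{*+\dim E_I}\big(Z_I(T'),Z_I(T')\setminus Q;\oo_{E_I}^\vee\big)^{\Gamma_I}.
\]
The inclusion $Z_I\to Z_{III}$ at $r=(1,\dots,1)$, followed by enlargement of the atlas, gives the right arrow of a natural diagram
\begin{equation}\label{eq:chart}
\cL(T')\longleftarrow\hocolim_{T_0\to\dots\to T_p\to T'}\cL(T_0)\longrightarrow\cC(T'|x).
\end{equation}

\begin{fact}[Duality {\cite[\S\S 4, 6]{P16}, \cite[\S 4]{P19}}]\label{fact:duality}
\leavevmode
\begin{itemize}
\item[(a)] Enlarging an atlas is a quasi-isomorphism, and $H_k(\cC(T))=\check H_c^{d(T)-k}(\cM(T);\Q)\otimes\oo_T$.
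\item[(b)] The maps \eqref{eq:chart} are quasi-isomorphisms, the right one term by term. The isomorphism in (a) is locally Poincar\'e duality in the charts $Z_I$. Thus a $0$-cycle $v$ in $\cH(T;\cC)$ or $\cH(\partial T;\cC)$ has a rational \emph{degree} at each point of each $\cM(T')$. It is the local degree of $v(T')$ in a chart, normalized by a factor depending only on $I$.
\item[(c)] Call $v$ \emph{fundamental} if all of its degrees equal $1$. Then $\cH(T;\cC)$ contains a fundamental cycle, and concatenations of fundamental cycles are fundamental.
\end{itemize}
\end{fact}

Parts (a) and (b) are general properties of compact spaces with finite oriented implicit atlases with boundary. In Pardon's language, a fundamental cycle represents $1$ under his isomorphism $H_0(\cH(T;\cC))=\check H^0(\Mbar(T);\Q)$.

\begin{fact}[Perturbation Data {\cite[\S 4]{P19}}]\label{fact:theta}
A perturbation datum $\theta$ provides finite atlases as above, a quasi-isomorphism of modules $q:\cE^{\mathrm{cof}}\to\cE$, and module maps
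\[
v:\Q[\cS]\to\cC,\qquad\tilde v:\Q[\cS]\to\cE^{\mathrm{cof}},\qquad p:\cE^{\mathrm{cof}}\to\Q.
\]
Here $v$ is fundamental, $q\tilde v=\kappa v$, and $p$ induces the canonical isomorphism on homology. The virtual count of $T$ is $p\tilde v(T)$. In Setup II, all of this extends the data on the two ends.
\end{fact}

\emph{Floer data} on a contact manifold consist of a non-degenerate contact form, a compatible almost complex structure and a perturbation datum. Floer data on a cobordism consist of a tame almost complex structure and a perturbation datum, extending Floer data on the ends.

\subsection{A Canonical Count} It will be convenient to eliminate the choice of $p$. Let $\kappa:\cC\to\cE$ be any module map such that $\cE$ has no homology in negative degrees, and suppose given a module map $H_0(\cE)\to\Q$. Let $\cE_{\ge0}\subset\cE$ be the submodule of $0$-cycles and elements of positive degree. Its inclusion is a quasi-isomorphism. Define a module
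\begin{equation}\label{eq:D}
\cD=\{(c,\gamma)\in\cC\times(\Lambda\otimes\cE)\;:\;\gamma(0)=\kappa(c)\text{ and }\gamma(1)\in\cE_{\ge0}\}.
\end{equation}
The projection $\cD\to\cC$ is a pullback of the map in Lemma \ref{lem:path} with $g=0$, so it is a surjective quasi-isomorphism. We use it to define degrees and fundamental cycles in $\cD$. The class of $\gamma(1)$ in $H_0(\cE)$ defines a module map
\[
\nu:\cD\to\Q.
\]

\begin{lemma}[Counts]\label{lem:counts}
For each perturbation datum in Setup I or II, there is a fundamental module map $w:\Q[\cS]\to\cD$ such that $\nu w$ is Pardon's virtual count. In Setup II, it can be chosen to extend the maps so constructed for the ends.
\end{lemma}

\begin{proof}
Let $f$ be the inclusion $\cE^{\mathrm{cof}}_{\ge0}\to\cE^{\mathrm{cof}}$. By Lemma \ref{lem:path} and Fact \ref{fact:induction}, $\tilde v$ lifts to a module map $(m,\gamma)$ into $\Pi(f,p)$, extending the lifts chosen on the ends. Take $w=(v,q\gamma)$. Then $\nu w=p\gamma(1)=p\gamma(0)=p\tilde v$.
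\end{proof}

\section{Virtual Chains In Families}\label{sec:families}

This section is devoted to the following result.

\begin{theorem}[Composition]\label{thm:composition}
Let $X':Y^+\to Y^\circ$ and $X'':Y^\circ\to Y^-$ be exact cobordisms, and let $X$ be deformation equivalent to $X'\#X''$. Fix any Floer data on the three contact manifolds and any extensions to the three cobordisms. Then $\Phi_X\simeq\Phi_{X''}\circ\Phi_{X'}$.
\end{theorem}

\subsection{The Family} Join $X$ to the broken cobordism $(X',X'')$ by a family as in Setup IV \cite[\S 1.5]{P19}. We parametrize it by $t\in[0,1]$, with $X$ at $t=0$ and the broken cobordism at $t=1$.

A connected tree of Setup IV lies over $0$, over $1$ or over the open interval. For $i=0,1$, let $\cS_i$ consist of the connected trees over $i$ with non-empty moduli space. Trees $T$ over the open interval are the same as trees of Setup II for $X$. We give them the dimension $d(T)$ and the line $\oo_T$ of Setup II, so that these describe the fibers $\Mbar(T)_t$ of the map
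\[
\Mbar(T)\to[0,1].
\]
Each $T'\in\cS_i$ has an initial contraction $\rho T'$ over the open interval. For $i=1$, it contracts the edges labelled by orbits of $Y^\circ$. The functor $\rho$ commutes with concatenation.

From now on, $\cS$ denotes the following category of trees over the open interval. Take the trees in which every vertex has a non-empty compactified moduli space for some $t\in[0,1]$, possibly depending on the vertex, and take all their contractions. This category contains every $T$ with $\Mbar(T)\ne\emptyset$, and it satisfies $(*)$. Indeed, the closure properties are immediate. Finiteness follows from compactness, applied in turn to the part of a tree in $Y^+$, to its cobordism vertices and to its parts in $Y^-$.

Choose a finite invariant covering set of thickening data of Setup IV for each maximal $T\in\cS$. Together with the sets in the given Floer data, this defines $B(T)$ for all trees in $\cS$, $\cS_0$ and $\cS_1$.

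Call a map $Z\to[0,1]$ a \emph{submersion} if every point of $Z$ has a neighborhood on which the map is a projection $N\times U\to U$, with $U\subset[0,1]$ open.

\begin{lemma}[Local Triviality]\label{lem:trivial}
Let $T\in\cS$.
\begin{itemize}
\item[(a)] In Fact \ref{fact:gluing}, the space $G_{T'/\!/T}$ is locally the product of a gluing space of Setup II, a Euclidean space and the $t$-interval. This product respects the faces in $\cS$. Hence each fiber $\Mbar(T)_t$, including $t=1$, inherits an oriented implicit atlas with boundary.
\item[(b)] The spaces $Z_I(T)$ and $Z_{IJB}(T)$ are submersions over $[0,1]$.
\end{itemize}
\end{lemma}

\begin{proof}
Away from $t=1$, part (a) holds by the definition of the gluing parameters \cite[\S\S 2--3]{P19}. At $t=1$, that definition gives the product of the Setup II space for $\rho T'\to T$ with a space of parameters for the middle level. Written multiplicatively, these are $\eta=e^{-\ell}$, where $\ell$ is the neck length, a number $h_e\ge0$ for each edge in $Y^\circ$, and a number $h_v\ge0$ for each vertex in $\R\times Y^\circ$. They satisfy
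\[
h_v=h_eh_{v'}\qquad\text{for each edge }e:v\to v'\text{ in }Y^\circ,
\]
where $h_v$ means $\eta$ for a vertex in $X'$ and $1$ for a vertex in $X''$.

We use the change of variables from Pardon's proof that these spaces are manifolds. If $v'$ lies in $\R\times Y^\circ$, set $q_e=h_e^2-h_{v'}^2$. The equation $(h_e+\sqrt{-1}\,h_{v'})^2=q_e+2\sqrt{-1}\,h_v$ has a unique solution in the closed first quadrant, depending continuously on $(q_e,h_v)$. Working down from the root, we see that $\eta\ge0$ and the numbers $q_e\in\R$ are free coordinates. Since $\eta$ is a coordinate on $[0,1]$ near $1$, this proves (a). The claim about $Z_I(T)$ follows.

Now fix a point $(e,r,y)$ of $Z_{IJB}(T)$ and set $I_0=I_r$. By (a) and Fact \ref{fact:gluing} for $I_0\subset J$, a neighborhood of $y$ is modelled on $N\times E_{J\setminus I_0}\times U$. Near our point, the equations $\kappa_\beta=r_\beta e_\beta$ determine $e_\beta$ for $\beta\in I_0$, and they determine the $E_{J\setminus I_0}$ coordinate of $y$. The regularity condition holds automatically nearby, by Fact \ref{fact:gluing} for the inclusions $I_0\subset I_1$ with $I_1\subset I$. So $N$, $r$, $(e_\beta)_{\beta\notin I_0}$ and $t\in U$ give free coordinates.
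\end{proof}

\subsection{Vertical Chains} Let $Z$ be a space over $[0,1]$, and let $K\subset[0,1]$ be a closed interval or a point.

\begin{definition}
A \emph{vertical simplex} over $K$ is a continuous map $\Delta^k\times K\to Z$ over $[0,1]$. These form a simplicial set, whose rational chain complex is denoted $C^K_*(Z)$. Relative complexes are defined as quotients.
\end{definition}

This is a presheaf in $K$, and $C_*^{\{t\}}(Z)$ is the singular complex of the fiber $Z_t$. A vertical simplex in a fiber product is a pair of vertical simplices. So the Eilenberg--Zilber map gives an associative and symmetric product
\begin{equation}\label{eq:EZ}
C^K_*(Z)\otimes C^K_*(Z')\to C^K_*(Z\times_{[0,1]}Z'),
\end{equation}
which commutes with restriction in $K$.

\begin{lemma}[Germs]\label{lem:germs}
If $Z\to[0,1]$ is a submersion, then $K\mapsto C^K_*(Z)$ is continuous. The same holds relative to any open subset of $Z$.
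\end{lemma}

\begin{proof}
Fix $t$ and a side. For $O\subset Z$ open, let $\mathcal G(O)$ be the colimit of $C^K_*(O)$ over collars. By compactness of $\Delta^k$, the germ of a vertical simplex lies in $O$ exactly when its restriction to $t$ does. Thus $\mathcal G(O)$ depends only on $O_t$, and $\mathcal G$ commutes with finite intersections and directed unions. Barycentric subdivision in $\Delta^k$ shows, as for singular chains, that $\mathcal G(O)+\mathcal G(O')\to\mathcal G(O\cup O')$ is a quasi-isomorphism.

By Mayer--Vietoris, it is enough to prove that $\mathcal G(O)\to C_*(O_t)$ is a quasi-isomorphism when $O$ lies in a product chart. Then $\mathcal G(O)$ is spanned by germs of maps $\Delta^k\times K\to O_t$. The germs that are constant in $K$ give a right inverse to restriction. Contracting $K$ linearly to $t$ and applying the prism operator shows that it is a homotopy inverse. The relative case follows from the five lemma.
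\end{proof}

Now define $\cC_K(T)$ and $\cE_K(T)$ for $T\in\cS$ by the formulas \eqref{eq:virtual} and \eqref{eq:modules}. We use chains of trees in $\cS$, replace $C_*$ by $C^K_*$, and replace $E_B$ by $E_B\times[0,1]$. For trees in $Y^\pm$ we keep Pardon's complexes. Their elements, like the fixed cycles in the $E_\beta$, enter products as vertical chains that are constant in $t$.

Thickening data are attached to connected trees, and regularity is a fiberwise condition. Therefore concatenation of curves maps the fiber product over $[0,1]$ of the spaces $Z_{I_jJ_jB_j}(T_j)$ to the corresponding space for $\#_jT_j$. With the product \eqref{eq:EZ}, Pardon's formulas make $\kappa:\cC_K\to\cE_K$ a map of modules over $\cS$. Since $K$ is contractible, $H_*(\cE_K)=\Q$. So \eqref{eq:D} gives a presheaf of modules with a map to the constant presheaf,
\[
\nu:\cD_K\to\Q.
\]
For $0<t<1$, the module $\cC_{\{t\}}$ is the virtual complex of Setup II for the cobordism at $t$, with the restricted atlas. Trees whose moduli space is empty at $t$ contribute zero to it.

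\begin{lemma}[Fibers]\label{lem:fibers}
Let $T\in\cS$, and let $F(K)$ be either $\cH(T;\cD_K)$ or $\cH(\partial T;\cD_K)$. Then $F$ is continuous and $H_k(F_t)=0$ for $k>0$. For $0<t<1$, the fundamental cycles in $F_t$ form a single homology class.
\end{lemma}

\begin{proof}
We may replace $\cD_K$ by $\cC_K$. Then $F$ is built from relative vertical chains on the spaces $Z_{IJB}$ by finitely many extensions, shifts and (co)invariants under finite groups. So it is continuous by Lemmas \ref{lem:trivial} and \ref{lem:germs}.

Filtering by faces, the graded pieces of $F_t$ are the $\Aut(T'/T)$-invariants of $\cC_{\{t\}}(T')\otimes\oo_{T'}^\vee$, shifted down by $d(T')$. By Lemma \ref{lem:trivial}(a), Fact \ref{fact:duality}(a,b) applies to every fiber. So these pieces have no homology in positive degrees, and a class in degree zero is determined by its degrees at points. This gives the vanishing. It also shows, by induction starting from the smallest faces, that a $0$-cycle whose degrees all vanish is a boundary. Fundamental cycles exist by Fact \ref{fact:duality}(c).
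\end{proof}

\subsection{The Two Ends} We next transfer the given Floer data to the modules $\cD_{\{0\}}$ and $\cD_{\{1\}}$. Apply Lemma \ref{lem:counts} to the three contact manifolds, and then to the three cobordisms.

The formulas \eqref{eq:modules} and \eqref{eq:D} define $\cD(T')$ for $T'\in\cS_i$. Such a tree is a concatenation of trees in the contact manifolds and in $X$ (if $i=0$) or in $X'$ and $X''$ (if $i=1$). Multiplying the maps of Lemma \ref{lem:counts} gives chains $w(T')$ in $\cD(T')$. They satisfy \eqref{eq:master}, they are fundamental, and they are multiplicative under concatenation.

For $T\in\cS$, consider the sum over the top-dimensional faces of the fiber over $i$,
\[
\sigma_iT=\sum_{\substack{T'\to T,\ T'\in\cS_i\\ d(T')=d(T)}}\frac{T'}{|\Aut(T'/T)|}.
\]
Here $\oo_{T'}$ is identified with the fiber orientation $\oo_T$. Thus $\sigma_i$ is the cellular subdivision map of the fiber. It commutes with $\partial$; this is the part over $i$ of the identity $\partial^2=0$ in Setup IV. It commutes with concatenation because faces of a concatenation are tuples of faces. The numbers $\nu w(\sigma_iT)$ are the terms over $i$ in Pardon's master equation for Setup IV \cite[\S 1.5]{P19}. That is, for maximal $T$,
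\begin{equation}\label{eq:endcounts}
\nu w(\sigma_0T)\ \text{ and }\ \nu w(\sigma_1T)\quad\text{are the counts that define}\quad\Phi_X\ \text{ and }\ \Phi_{X''}\circ\Phi_{X'}.
\end{equation}

The chains $w(T')$ use thickening data that do not extend over the family. We remove these data as follows.

\begin{lemma}[Ends]\label{lem:ends}
For $i=0,1$, there is a module map $w_i:\Q[\cS]\to\cD_{\{i\}}$ that extends $w$ on $Y^\pm$ and satisfies $\nu w_i=\nu w\sigma_i$.
\end{lemma}

\begin{proof}
For $T\in\cS$, form the following homotopy colimits over chains $T_0\to\dots\to T_p\to T$ with all $T_j\in\cS_i$:
\[
\cC^{\mathrm{big}}(T)=\hocolim\cC(T_0;B(T_p))\qquad\text{and}\qquad\cC^{\mathrm{small}}(T)=\hocolim\cC(T_0;B(\rho T_p)).
\]
These are modules over $\cS$, with Pardon's modules on $Y^\pm$. Define the two versions of $\cE$ in the same way. They have no homology in negative degrees, and they have canonical maps $H_0\to\Q$. So \eqref{eq:D} gives module maps that commute with $\nu$,
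\begin{equation}\label{eq:zigzag}
\cD^{\mathrm{big}}\xleftarrow{\ f\ }\cD^{\mathrm{small}}\xrightarrow{\ g\ }\cD_{\{i\}}.
\end{equation}
The map $f$ enlarges the atlas, so it is a quasi-isomorphism. The map $g$ applies $\rho$ to the chain of trees and pushes forward along the thickenings of $\Mbar(T_0)\to\Mbar(\rho T_0)_i$.

If $T$ has a face in $\cS_i$, then $\nu$ is onto for both $\cD^{\mathrm{big}}(T)$ and $\cD^{\mathrm{small}}(T)$. Otherwise both complexes vanish. Hence Lemma \ref{lem:path} applies to $(f,\nu)$. Lift the module map $w\sigma_i:\Q[\cS]\to\cD^{\mathrm{big}}$ to a map $(m,\gamma)$ into $\Pi(f,\nu)$, using constant paths on $Y^\pm$. Then $w_i=gm$ has the required properties.
\end{proof}

Note that the classes of $w\sigma_i$ and $w_i$ correspond under \eqref{eq:zigzag} after applying $\cH(T;-)$.

\subsection{Continuity Of The Fundamental Class} Fix $T\in\cS$. Define $c_t\in H_0(\cH(T;\cD_{\{t\}}))$ to be the fundamental class if $0<t<1$, and the class of $w_t$ if $t=0,1$.

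\begin{proposition}\label{prop:continuous}
The family $c_t$ is continuous.
\end{proposition}

\begin{proof}
Fix $t$ and a side. By Lemma \ref{lem:fibers}, the class $c_t$ extends to a cycle $v$ over a collar $K$. We must show that $v|_{t'}$ is fundamental for all $t'\ne t$ close to $t$. Since $\Mbar(T)$ is compact, it suffices to show that each $x\in\Mbar(T)_t$ has a neighborhood in $\Mbar(T)$ on which these cycles have degree $1$. We work with the image of $v$ in $\cC_K$, and choose $I$ and $Q$ as in \eqref{eq:chart}.

{\bf Passing To A Chart.} Form \eqref{eq:chart} with vertical chains. All three terms are continuous by Lemma \ref{lem:germs}, and the arrows are quasi-isomorphisms at $t$. So after shrinking $K$, the localization of $v$ at $x$ corresponds, up to a boundary, to a collection $u$ of vertical chains $u(T')$ in $Z_I(T')$. This collection satisfies \eqref{eq:master} modulo simplices that avoid $Q$.

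Only finitely many compact simplices occur in these relations. Hence the relations also hold after localizing at any point near $x$, and $u$ satisfies \eqref{eq:master} modulo simplices that avoid an invariant neighborhood $O$ of $Q$ in $Z_I(T)|_K$. We take $O$ so small that it meets only faces passing through $Q$.

Stratify $O$ by the faces in $\cS$. If $y\in O$ lies over $t'$ in the open stratum of $T'$, let $\delta(y)$ be the normalized local degree of $u(T')|_{t'}$ at $y$. This is independent of the lift of $y$ to $Z_I(T')$, by naturality. On the zero set of $\kappa_I$, the function $\delta$ gives the degrees of $v$ near $x$. It remains to prove that $\delta$ is locally constant and equals $1$ on $Q$.

{\bf Local Constancy.} We show by induction on $T'$ that $\delta$ is locally constant on the part of $Z_I(T')$ over $O$. By Lemma \ref{lem:trivial}(a), a point there has a neighborhood $N\times U$ with $N$ a ball or a half-ball and $U$ an interval. On the connected set $\operatorname{int}(N)\times U$, the function $\delta$ has a constant value $c$, by homotopy invariance of the local degree.

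A chain of degree $c$ in a half-ball, whose boundary lies in $\partial N$, has boundary of degree $c$ there. So \eqref{eq:master} gives $\delta=c$ on the codimension one strata in $\partial N\times U$. Here the weight $1/|\Aut(T''/T')|$ cancels the multiplicity of the map from the face $T''$. Any other point of $\partial N\times U$ comes from a point of $Z_I(T'')$ for such a face, and that point is a limit of points in the open stratum of $T''$. By induction, $\delta=c$ there as well.

{\bf The Value On $Q$.} If $0<t<1$, then $\delta=1$ on $Q$ because $v|_t$ is fundamental. Suppose that $t=i$ is an endpoint. Using \eqref{eq:chart}, represent the localization of the chains $w(T')$, for the faces $T'\in\cS_i$ of $T$, by chains $u'(T')$ in $Z_I(T')$. The previous step applies equally to $u'$ and the stratification by $\cS_i$. Since $w$ is fundamental, $u'$ has degree $1$ at all points near $Q$.

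The set $I$ is contained in every atlas that occurs in \eqref{eq:zigzag} over the faces of $T$. So the right arrow of \eqref{eq:chart} commutes with $f$ and $g$. It follows that $u|_i$ is homologous to $u'\sigma_i$ modulo simplices that avoid $Q$. Therefore $\delta=1$ at those points near $Q$ that lie in the open strata of the faces occurring in $\sigma_iT$. Every point of $Q$ is a limit of such points, so $\delta=1$ on $Q$.
\end{proof}

\subsection{The Homotopy} We can now assemble the pieces.

\begin{proof}[Proof of Theorem \ref{thm:composition}]
Apply $\cP$ to the presheaf $K\mapsto\cD_K(T)$ for each $T\in\cS$. This gives a module $\cP\cD$, on which the modules of $Y^\pm$ act through constant elements. We construct a module map
\[
\mathbf w:\Q[\cS]\to\cP\cD
\]
that extends $w$ on $Y^\pm$, such that $e_i\mathbf w=w_i$ for $i=0,1$ and $e_t\mathbf w$ is fundamental for $0<t<1$.

{\bf Induction Step.} We use Fact \ref{fact:induction}. For a maximal tree $T$, set
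\[
F(K)=\cH(T;\cD_K)\qquad\text{and}\qquad G(K)=\cH(\partial T;\cD_K).
\]
Since $T$ has finitely many faces, $\cH(T;\cP\cD)=\cP F$ and $\cH(\partial T;\cP\cD)=\cP G$. The earlier choices give an invariant cycle $z\in\cP G$. The evaluations are multiplicative, so $e_iz$ is the restriction of $w_i$. For the same reason, $e_tz$ is fundamental for $0<t<1$ by Fact \ref{fact:duality}(c). By Lemma \ref{lem:fibers}, $[e_tz]$ is then the restriction of $c_t$ for every $t$.

Lemma \ref{lem:fibers} and Proposition \ref{prop:continuous} supply the remaining hypotheses of Lemma \ref{lem:patch}. We obtain a lift of $z$ to $\cP F$ with the required evaluations. Averaging over $\Aut(T)$ preserves these conditions and completes the step.

{\bf From Counts To Algebra Maps.} Let $\Omega=\cP\Q$. The composite $\mathbf n=\cP(\nu)\circ\mathbf w$ assigns to each $T\in\cS$ a count
\[
\mathbf n(T):\oo_T\to\Omega_{d(T)}\qquad\text{with}\qquad d_\Omega\mathbf n(T)=\mathbf n(\partial T).
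\]
These counts are invariant under automorphisms and multiplicative under concatenation. On trees in $Y^\pm$ they are the rational counts that define the differentials of $A(Y^\pm)$.

For a maximal tree with input $\gamma$ and outputs $\gamma_1,\dots,\gamma_k$, the line $\oo_T$ is $\oo_\gamma\otimes(\bigotimes_j\oo_{\gamma_j})^\vee$. So $\mathbf n(T)$ is an even map $\oo_\gamma\to\Omega\otimes\bigotimes_j\oo_{\gamma_j}$. Insert these maps into the formula for a cobordism map \cite[\S\S 1.2--1.3]{P19}, with the same symmetry factors, summing over all maximal $T\in\cS$. The sum is finite for each $\gamma$ by $(*)$. It defines an algebra map
\[
H:A(Y^+)\to\Omega\otimes A(Y^-).
\]

A codimension one face of a maximal $T$ has exactly one symplectization vertex. The faces with this vertex in $Y^+$ give the terms of $H\partial$, and those with this vertex in $Y^-$ give the terms of $(1\otimes\partial)H$, with the opposite sign. This is the calculation which shows that cobordism maps are chain maps. It uses only invariance, multiplicativity and the Koszul rule, so it is valid with coefficients in the graded-commutative algebra $\Omega$. Thus the equation $d_\Omega\mathbf n(T)=\mathbf n(\partial T)$ reads
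\[
(d_\Omega\otimes1)H=\pm\big(H\partial-(1\otimes\partial)H\big)
\]
on generators, and hence everywhere. The overall sign depends only on the orientation convention for $\R$. If it is negative, compose $H$ with the algebra automorphism $(-1)^{\deg}$ of $\Omega$, which does not change the endpoints.

So $H$ is a cdga map. By Lemma \ref{lem:ends} and \eqref{eq:endcounts}, it is an $\Omega$-homotopy from $\Phi_X$ to $\Phi_{X''}\circ\Phi_{X'}$. Lemma \ref{lem:homotopy}(a) turns it into a homotopy, since $A(Y^+)$ is Sullivan when its generators are ordered by period \cite[\S 3.1]{Ch}.
\end{proof}

\section{Contact Homology}\label{sec:contact}

We now deduce the results of the introduction. Write $A_{\mathbf a}$ for the contact dg-algebra of $(Y,\xi)$ with Floer data $\mathbf a$.

\subsection{The Contact DG-Algebra} Deformation invariance is a special case of the composition law.

\begin{proof}[Proof of Theorem \ref{thm:main}]
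Part (c) is Theorem \ref{thm:composition}. For (b), fix Floer data on $Y^\pm$. Fix one representative $X'$ of the deformation class, let $X''$ be the symplectization of $Y^-$, and choose Floer data on both. Any representative $X$ is deformation equivalent to $X'\#X''$. So for any Floer data on $X$, the map $\Phi_X$ is homotopic to the fixed map $\Phi_{X''}\circ\Phi_{X'}$.

For (a), the trivial cobordism gives a well-defined class $\phi_{\mathbf{ab}}:A_{\mathbf a}\to A_{\mathbf b}$ in $\mathbf{Ho}$ by (b). By (c), we have $\phi_{\mathbf{bc}}\phi_{\mathbf{ab}}=\phi_{\mathbf{ac}}$. These maps are quasi-isomorphisms \cite[Lem 1.2]{P19}, so they are invertible by Lemma \ref{lem:homotopy}(c). Being invertible and idempotent, $\phi_{\mathbf{aa}}$ is the identity. Thus the $\phi_{\mathbf{ab}}$ identify the algebras $A_{\mathbf a}$ canonically in $\mathbf{Ho}$. By (c), cobordism maps respect these identifications, and we obtain a functor.

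Finally, Pardon constructs Floer data on disjoint unions for which the algebras and cobordism maps are tensor products \cite[\S\S 1.7, 4]{P19}. Tensor products preserve homotopy, so the functor is symmetric monoidal.
\end{proof}

\subsection{Linearized Contact Homology} We define $\Aug_h(Y,\xi)$ to be the set of morphisms $A(Y,\xi)\to\Q$ in $\mathbf{Ho}$, and we set $LCH_{[\epsilon]}(Y,\xi)=LH(A_{\mathbf a},\epsilon)$ for any representative.

\begin{proof}[Proof of Theorem \ref{thm:lin}]
By Theorem \ref{thm:main}, $\Aug_h$ is a contravariant functor on $\mathbf{Cob}_n$. It surjects onto $\Aug$ by Lemma \ref{lem:transport}(c).

Let $\Phi$ be a cobordism map and suppose that $\epsilon^+\simeq\epsilon^-\Phi$. Consider the maps $L\Phi\circ\tau$, where $\tau$ is an inner isomorphism from the linearized homology at $\epsilon^+$ to that at $\epsilon^-\Phi$. They form one orbit under the inner automorphisms of the source. By Lemma \ref{lem:transport}(b), this orbit depends only on the homotopy class of $\Phi$. By Lemma \ref{lem:transport}(a), these orbits are compatible with inner isomorphisms of the target and with composition. If $\Phi\simeq\mathrm{Id}$, the orbit consists of the inner isomorphisms. Applied to trivial cobordisms, this gives the claimed identifications between the models of $LCH_{[\epsilon]}$. Applied to arbitrary cobordisms, it gives (a). Part (b) follows because a filling is a cobordism to the empty set and $A(\emptyset)=\Q$.

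For (c), let $\alpha=\lambda|_{\partial W}$. Let $A^L_{\mathbf a}$ be the Sullivan subalgebra generated by the orbits of period at most $L$, and define $LCH^L$ as its linearized homology at $\epsilon_W$. Let $\mathbf a$ and $\mathbf b$ be two choices of Floer data with contact form $\alpha$. On the trivial cobordisms between them, and in the families of Section \ref{sec:families}, use almost complex structures that preserve $\xi$, are compatible with $d\alpha$ there, and send the Liouville field to the Reeb field. Then $d\alpha$ is non-negative on all curves, so no tree in $\cS$ increases the period. Hence the cobordism maps and the $\Omega$-homotopies preserve each $A^L$.

It follows that both composites of $\Phi_{\mathbf{ab}}$ and $\Phi_{\mathbf{ba}}$ are homotopic on $A^L$ to maps defined by $\R$-invariant structures. Those maps are triangular isomorphisms by the proof of \cite[Lem 1.2]{P19}. So $\Phi_{\mathbf{ab}}:A^L_{\mathbf a}\to A^L_{\mathbf b}$ is a homotopy equivalence for each $L$.

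Let $\epsilon_{\mathbf a}$ and $\epsilon_{\mathbf b}$ be augmentations defined by $W$. Theorem \ref{thm:composition} gives a homotopy $h:\epsilon_{\mathbf a}\simeq\epsilon_{\mathbf b}\Phi_{\mathbf{ab}}$, which restricts to every $A^L_{\mathbf a}$. By Lemma \ref{lem:transport}, the maps $L\Phi_{\mathbf{ab}}\circ\tau_h$ are isomorphisms for all $L$ and commute with the maps induced by inclusion.
\end{proof}

\begin{remark}[Higher Homotopies]
We have not shown that the homotopy of Theorem \ref{thm:composition} is unique up to a higher homotopy, or that it is coherent for triple compositions. This is why inner automorphisms appear in Theorem \ref{thm:lin}. Vertical chains make sense over any base, but a proof along these lines would need Fact \ref{fact:gluing} for families with several necks, which is not stated in \cite{P19}.
\end{remark}

\end{document}
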